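\documentclass[12pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{enumitem}
\usepackage{titlesec}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Ltheorem}{Theorem}
\renewcommand{\theLtheorem}{\Alph{Ltheorem}}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\titlelabel{\thetitle.\ }
\titleformat*{\section}{\normalsize\bfseries\centering}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\nz}{\operatorname{nz}}

\title{Almost all powers of an integer have\\ many non-zero digits%
\thanks{{\em 2020 Mathematics Subject Classification}: Primary 11A63;
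Secondary 11J87, 37A44, 43A46.
{\em Keywords:} digits of powers, balanced expansion, Subspace Theorem,
Furstenberg set.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
Let $a,b\geq 2$ be multiplicatively independent integers, and let
$\nz_a(m)$ be the number of non-zero digits of $m$ in base $a$. We prove
that:
\begin{enumerate}[label={\rm(\roman*)},itemsep=0pt]
\item at most $WN^{o(1)}$ of the integers $m,mb,\ldots,mb^{N-1}$ have at
most $W$ non-zero digits in base $a$, uniformly in $m$ and $W$;
\item $\nz_a(b^n)=n^{1-o(1)}$ as $n\to\infty$ through a set of density one;
\item $\sum_{n<N}\nz_a(b^n)=N^{2-o(1)}$.
\end{enumerate}
In particular, for almost all $n$, the binary expansion of $3^n$ contains
$n^{1-o(1)}$ ones.
\end{abstract}

\section{Introduction}
\label{sect:intro}

Expansions in two unrelated bases are expected to carry no information
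about each other. The simplest test of this principle is to write the
powers of one base in the other. Throughout this paper, $a,b\geq 2$ are
{\em multiplicatively independent} integers, that is, $\log b/\log a$ is
irrational. The digits of $b^n$ in base $a$ are believed to behave like
random ones, and so the number of non-zero digits should grow linearly in
$n$. What has been proved is much weaker. Senge and Straus showed that this
number tends to infinity (cf.~\cite{SengeStraus}), and Stewart used linear
forms in logarithms to bound it from below by a multiple of
$\log n/\log\log n$ (cf.~\cite{Stewart}).

If one asks only about most exponents $n\leq N$, then more can be said about
the two ends of the expansion. Periodicity and equidistribution control a
logarithmic number of digits (cf.~\cite{Lagarias} and~\cite{DupuyWeirich}).
Estimates for exponential sums modulo prime powers, which go back to
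Korobov, reach about $(\log N)^{3/2}$ of the rightmost digits
(cf.~\cite{Korobov} and~\cite{KMS}). These methods do not see the bulk of
the expansion. They leave open the problem of finding the {\em exponent} of
growth, and even of showing that it is positive. We are not aware of any
earlier lower bound of the form $n^c$ with $c>0$, whether for most $n$, on
average, or just for infinitely many $n$.

We work with balanced digits, as do Dikranjan and Luk\'acs. In order to
compute quasi-convex hulls, they read off the balanced base-$p$ digits of a
point from the values of the characters $y\mapsto p^ky$: where the
characters stay near $0$, the digits vanish. They ran this argument once in
the $p$-adic integers and once in the circle group $\T=\R/\Z$
(cf.~\cite[4.1, 4.6, 5.2]{DikLuk}). We apply a similar elementary dictionary to the
two-parameter family $y\mapsto a^ib^jy$, and we use the real and $p$-adic
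places simultaneously through the Subspace Theorem.

For $y\in\R$, we put $\langle y\rangle=\lfloor y+\frac12\rfloor$ and
$\|y\|=|y-\langle y\rangle|$. The latter is also defined for $y\in\T$.

\begin{definition}
For a positive integer $m$, we denote by $\nz_a(m)$ the number of non-zero
digits in the usual base-$a$ expansion of $m$, and by $\ell_a(m)$ the least
number of terms in a representation
$m=\pm a^{k_1}\pm\cdots\pm a^{k_l}$ with integers $k_1,\ldots,k_l\geq 0$.
\end{definition}

The word length $\ell_a(m)$ is at most the sum of the digits of $m$, and so
\begin{align}\label{eq:intro:compare}
\ell_a(m)\leq (a-1)\nz_a(m)\leq (a-1)\left(1+\frac{\log m}{\log a}\right).
\end{align}
Nathanson compared the word metrics of two bases by showing that
$\ell_a(b^n)$ is unbounded (cf.~\cite{Nathanson}). Our main result
determines the exponent of growth of both $\ell_a(b^n)$ and $\nz_a(b^n)$,
for almost all $n$ and on average.

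\begin{Ltheorem}\label{thm:A}
For every $\varepsilon>0$, there is a constant $C=C(a,b,\varepsilon)$ such
that
\begin{align}\label{eq:intro:A}
\sum_{n=0}^{N-1}\frac{1}{\ell_a(mb^n)}\leq CN^\varepsilon
\end{align}
for all positive integers $m$ and $N$. Consequently, if $f$ is either of
the functions $\ell_a$ and $\nz_a$, then:
\begin{enumerate}[label={\rm(\roman*)},itemsep=0pt]
\item for every $W\geq 1$, at most $aCWN^\varepsilon$ of the exponents
$0\leq n<N$ satisfy $f(mb^n)\leq W$;
\item $\log f(b^n)/\log n\longrightarrow 1$ as $n\to\infty$ through a set of
natural density one;
\item $\sum_{n<N}f(b^n)=N^{2-o(1)}$.
\end{enumerate}
\end{Ltheorem}

Apart from the factor $N^\varepsilon$, these estimates are best possible
(see Example~\ref{ex:pow:sharp}). Since $m$ is arbitrary, (i) holds in every
interval of $N$ consecutive exponents. Theorem~\ref{thm:A} falls short of the
full conjecture in two respects: it does not give a linear bound, and it does
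not improve Stewart's bound for a prescribed exponent. The constant $C$ is
not effective.

Theorem~\ref{thm:A} is proved in \S\ref{sect:pow}. It rests on a local
statement about the digits of an arbitrary real number and of its multiples
by the powers of $b$.

\begin{definition}
For $x\in\R$ and $i,j\in\Z$, put
\begin{align}
d_x(i,j)=\langle a^{i+1}b^jx\rangle-a\langle a^ib^jx\rangle .
\end{align}
We call $d_x(\cdot,j)$ the $j$-th {\em row} of $x$. It is the sequence of
balanced base-$a$ digits of $b^jx$. For an interval $I$, we denote by
$w_x(I,j)$ the number of integers $i\in I$ such that $d_x(i,j)\neq 0$.
\end{definition}

\begin{Ltheorem}\label{thm:B}
For every $\varepsilon>0$, there is a constant $C=C(a,b,\varepsilon)$ such
that for every $x\in\R$ and every positive integer $N$,
\begin{align}\label{eq:intro:B}
\sum_{\substack{0\leq j<N\\ w_x([0,N),j)\geq 1}}
\frac{1}{w_x([-2N,3N),j)}\leq CN^\varepsilon .
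\end{align}
\end{Ltheorem}

The proof of Theorem~\ref{thm:B} occupies \S\ref{sect:rows}. Runs of zero
digits have long been treated as Diophantine approximations
(cf.~\cite{SengeStraus} and~\cite{Stewart}), and the Subspace Theorem is a
familiar tool in the study of digits (cf.~\cite{AdamBug}). It can, however,
handle only a bounded number of runs at a time. We therefore apply it to a
grid with a fixed number of very large cells, where it gives a bound that is
sharp up to a constant and uniform in $x$ (Theorem~\ref{thm:rows:sparse}).
The uniformity allows us to repeat the argument inside every cell. This bound
and the induction on scales are the new steps.

Viewing the numbers $a^ib^jx$ as a planar array goes back at least to Rudolph
(cf.~\cite{Rudolph}), and Tao studied the regions where such an array is
close to an integer (cf.~\cite[\S7]{Tao}). The form of Theorem~\ref{thm:B}
was suggested by two analogues without carries. One is the lemma of Haj\'os
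that a non-zero real polynomial divisible by $(1+X)^n$ has more than $n$
terms (cf.~\cite{Hajos}). The other is discrete unique continuation in the
plane (cf.~\cite{BLMS} and~\cite{LiZhang}). None of these results is used in
the proofs.

Theorem~\ref{thm:B} also limits the time that an orbit of $\times a$ and
$\times b$ can spend near $0$. This is the content of the next theorem, which
is proved in \S\ref{sect:orb}.

\begin{Ltheorem}\label{thm:C}
For every $\varepsilon>0$, there is a constant $C=C(a,b,\varepsilon)$ such
that for every finite positive Borel measure $\mu$ on $\T$ and every
$Q\geq 3$,
\begin{align}
\mu\{t \mid \|t\|\geq \tfrac1Q\}\leq C(\log Q)^\varepsilon
\sup_{i,j\geq 0}\mu\{t\mid \|a^ib^jt\|\geq \tfrac1{2a}\}.
\end{align}
\end{Ltheorem}

For $\varepsilon=1$, this is elementary, and with only one base the exponent
$1$ cannot be lowered (see Example~\ref{ex:orb:one}). The case
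$\varepsilon=0$ would force every probability measure whose Fourier
coefficients are uniformly close to $1$ on $\{a^ib^j\mid i,j\geq0\}$ to have
an atom at $0$. It would thus answer the question of Badea, Grivaux, and
Matheron whether $\{2^i3^j\}$ is a Kazhdan set
(cf.~\cite[Question~6.2]{BGM}). We do not settle that question.

\medskip

Three problems remain that our method does not resolve.

\begin{problem}
Is there $c>0$ such that $\nz_a(b^n)\geq n^c$ for every sufficiently large
$n$?
\end{problem}

\begin{problem}
Can $N^\varepsilon$ be replaced with a power of $\log N$ in
Theorems~\ref{thm:A} and~\ref{thm:B}?
\end{problem}

\begin{problem}
Does Theorem~\ref{thm:A}{\rm(ii)} hold with the Fibonacci numbers in place of
$b^n$?
\end{problem}

\section{Preliminaries: Balanced digits and the Subspace Theorem}
\label{sect:prel}

This section contains the dictionary between digits and characters, and the
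form of the Subspace Theorem that is needed in \S\ref{sect:rows}. We fix once
and for all a positive integer $\gamma$ such that $a^\gamma>ab$. For $x\in\R$
and $i,j\in\Z$, put
\begin{align}
u_x(i,j)=\frac{\langle a^ib^jx\rangle}{a^ib^j},\quad\text{so that}\quad
u_x(i+1,j)-u_x(i,j)=\frac{d_x(i,j)}{a^{i+1}b^j}.
\end{align}

\begin{lemma}\label{lemma:prel:digits}
Let $x\in\R$ and $i,j\in\Z$.
\begin{enumerate}[label={\rm(\alph*)},itemsep=0pt]
\item $d_{a^kb^lx}(i,j)=d_x(i+k,j+l)$ for all $k,l\in\Z$.
\item If $d_x(i,j)\neq0$, then $\|a^ib^jx\|\geq\frac1{2a}$.
\item Let $i<i'$. Then $u_x(i,j)=u_x(i',j)$ if and only if
$w_x([i,i'),j)=0$, and in this case $\|a^ib^jx\|\leq\frac12a^{i-i'}$.
\item Let $N$ be a positive integer. If $d_x(i,j)\neq 0$ and
$j-N<j_0\leq j$, then $w_x([i,i+\gamma N),j_0)\geq1$.
\item If $x>0$ and $i$ is the largest integer such that $a^ib^jx<\frac12$,
then $d_x(i,j)\neq0$, and $d_x(k,j)=0$ for all $k<i$.
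\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from the definition.

(b) If $\|y\|<\frac1{2a}$, then $|ay-a\langle y\rangle|<\frac12$, and so
$\langle ay\rangle=a\langle y\rangle$.

(c) If the digits in $[i,i')$ vanish, then $u_x(i,j)=u_x(i',j)$ by
telescoping. Conversely, suppose that both numbers are equal to $u$, and let
$i\leq k<i'$. Then $a^kb^ju=a^{k-i}\langle a^ib^jx\rangle$ is an integer, and
\begin{align}
|a^kb^jx-a^kb^ju|=a^{k-i'}\|a^{i'}b^jx\|\leq\tfrac12a^{k-i'}<\tfrac12 .
\end{align}
Thus, $u_x(k,j)=u$ for $i\leq k\leq i'$, and the digits in $[i,i')$ vanish.
The case $k=i$ gives the estimate.

(d) Otherwise, (c) yields $\|a^ib^{j_0}x\|\leq\frac12a^{-\gamma N}$. Then
$\|a^ib^jx\|\leq\frac12b^Na^{-\gamma N}<\frac1{2a}$, contrary to~(b).

(e) One has $\langle a^kb^jx\rangle=0$ for $k\leq i$, and
$\langle a^{i+1}b^jx\rangle\geq1$.
\end{proof}

\begin{lemma}\label{lemma:prel:length}
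For every positive integer $m$, one has $w_m(\R,0)\leq 2a\,\ell_a(m)$.
\end{lemma}

\begin{proof}
The function $\sigma(m)=\sum_{i\in\Z}\|a^im\|$ is subadditive on $\Z$, and
$\sigma(\pm a^k)=\sum_{i\geq1}a^{-i}\leq1$. Thus, $\sigma(m)\leq\ell_a(m)$.
By Lemma~\ref{lemma:prel:digits}(b), each non-zero digit contributes at least
$\frac1{2a}$ to $\sigma(m)$.
\end{proof}

Let $S$ consist of $\infty$ and the prime divisors of $ab$, and put
$R=\Z[\frac1{ab}]$. The letter $p$ always stands for a prime in $S$, except
in references to \cite{DikLuk}. The absolute values $|\cdot|_v$ are
normalized as usual, so that $\prod_{v\in S}|\xi|_v\geq1$ for every non-zero
$\xi\in R$. For $z=(z_1,z_2)\in\R^2$, put
\begin{align}
\varphi_v(z)=z_1\log|a|_v+z_2\log|b|_v
\quad\text{and}\quad
h(z)=\tfrac12\sum_{v\in S}|\varphi_v(z)|.
\end{align}
The product formula gives $\sum_{v\in S}\varphi_v=0$, and therefore
\begin{align}\label{eq:prel:height}
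\sum_{v\in S}\max\{-\varphi_v(z),-\varphi_v(z')\}=h(z-z').
\end{align}
Since $a$ and $b$ are multiplicatively independent, the vectors of exponents
in their prime factorizations are linearly independent. Hence, $h$ is a norm
on $\R^2$, and there is $\kappa>0$ such that
\begin{align}\label{eq:prel:kappa}
h(z_1,z_2)\geq\kappa|z_2|\quad\text{for all }(z_1,z_2)\in\R^2.
\end{align}
The number $u_x(i,j)$ belongs to $R$. It approximates $x$ at the real place
and $0$ at the finite ones:
\begin{align}\label{eq:prel:approx}
|x-u_x(i,j)|_\infty\leq e^{-\varphi_\infty(i,j)}
\quad\text{and}\quad
|u_x(i,j)|_p\leq e^{-\varphi_p(i,j)}.
\end{align}

The only deep result that we use is Schlickewei's $p$-adic version of
Schmidt's Subspace Theorem. For $\mathbf y\in R^n$, put
$H(\mathbf y)=\prod_{v\in S}\max\{1,|y_1|_v,\ldots,|y_n|_v\}$.

\begin{theorem}[{\cite{Schlickewei}, \cite[7.2.5]{BombGub}}]
\label{thm:prel:subspace}
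Let $n\geq2$ and $\delta>0$. For each $v\in S$, let $L_{v,1},\ldots,L_{v,n}$
be linearly independent linear forms in $n$ variables with rational
coefficients. Then the solutions $\mathbf y\in R^n$ of
\begin{align}
\prod_{v\in S}\prod_{k=1}^n|L_{v,k}(\mathbf y)|_v<H(\mathbf y)^{-\delta}
\end{align}
lie in finitely many proper linear subspaces of $\Q^n$.
\end{theorem}

It is convenient to pass to a limit in which the exceptional subspaces
disappear. Let $\{N_r\}_{r=1}^\infty$ be a sequence of positive integers that
tends to infinity, and let $\mathcal U$ be a non-principal ultrafilter on the
set of indices. Consider the sequences $(\xi_r)$ of rational numbers for
which there is a positive integer $D$ such that
\begin{align}
D\xi_r\in R\quad\text{and}\quad|\xi_r|_v\leq e^{DN_r}
\quad\text{for all } r \text{ and all } v\in S.
\end{align}
Identifying sequences that agree for $\mathcal U$-almost all $r$, we obtain a
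vector space $V$ over $\Q$. For $\xi\in V$, put
\begin{align}
\lambda_v(\xi)=\lim_{r\to\mathcal U}\frac{\log|\xi_r|_v}{N_r}
\in[-\infty,\infty).
\end{align}
Since $N_r\to\infty$, for every $v\in S$, including $v=\infty$, one has
$\lambda_v(\xi+\xi')\leq\max\{\lambda_v(\xi),\lambda_v(\xi')\}$, and
$\lambda_v(q\xi)=\lambda_v(\xi)$ for every non-zero $q\in\Q$. In particular,
non-zero vectors with pairwise distinct values of $\lambda_v$ are linearly
independent. By the product formula,
\begin{align}\label{eq:prel:product}
\sum_{v\in S}\lambda_v(\xi)\geq0\quad\text{for every non-zero }\xi\in V,
\end{align}
and so each $\lambda_v$ is finite on $V\backslash\{0\}$.

\begin{proposition}\label{prop:prel:bases}
Let $E$ be a finite-dimensional subspace of $V$, and let $B_v$ be a basis of
$E$ for each $v\in S$. Then
$\sum_{v\in S}\sum_{\xi\in B_v}\lambda_v(\xi)\geq0$.
\end{proposition}

\begin{proof}
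Put $n=\dim E$. The case $n=0$ is trivial, and the case $n=1$ is
(\ref{eq:prel:product}), so let $n\geq2$. Choose a basis of $E$ that is
represented by sequences in $R$, and let $\mathbf y_r\in R^n$ be the vector
of their $r$-th terms. Then $H(\mathbf y_r)\leq e^{cN_r}$ for a constant
$c>0$. The elements of $B_v$ are represented by the sequences
$(L_{v,k}(\mathbf y_r))$, where $L_{v,1},\ldots,L_{v,n}$ are linearly
independent rational linear forms. If the sum in question is less than
$-\delta$ for some $\delta>0$, then for $\mathcal U$-almost all $r$,
\begin{align}
\prod_{v\in S}\prod_{k=1}^n|L_{v,k}(\mathbf y_r)|_v<e^{-\delta N_r}
\leq H(\mathbf y_r)^{-\delta/c}.
\end{align}
By Theorem~\ref{thm:prel:subspace}, these $\mathbf y_r$ lie in finitely many
hyperplanes of $\Q^n$. As $\mathcal U$ is an ultrafilter, one hyperplane
contains $\mathbf y_r$ for $\mathcal U$-almost all $r$. Its equation is a
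non-trivial linear relation among the elements of the chosen basis, which is
impossible.
\end{proof}

\section{Powers that have few non-zero digits}
\label{sect:pow}

Here we deduce Theorem~\ref{thm:A} from Theorem~\ref{thm:B}. The point is
that the leading digits of $m,mb,\ldots,mb^{N-1}$ all lie in one interval of
length $O(N)$, however large $m$ is.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $i_n$ be the largest integer such that $a^{i_n}b^nm<\frac12$. For
$0\leq n<N$, one has $b^n<a^{\gamma N}$, and so
$i_0-\gamma N\leq i_n\leq i_0$. Put $x=a^{i_0-\gamma N}m$ and
$M=(\gamma+1)N$. By Lemma~\ref{lemma:prel:digits}(a) and~(e), the $n$-th row
of $x$ has a non-zero digit at the position $i_n-i_0+\gamma N\in[0,M)$. By
Lemma~\ref{lemma:prel:digits}(a) and Lemma~\ref{lemma:prel:length}, this row
has at most $2a\,\ell_a(mb^n)$ non-zero digits altogether. Therefore,
\begin{align}
\sum_{n=0}^{N-1}\frac1{\ell_a(mb^n)}\leq
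2a\sum_{n=0}^{N-1}\frac1{w_x([-2M,3M),n)},
\end{align}
and Theorem~\ref{thm:B}, applied with $M$ in place of $N$, yields
(\ref{eq:intro:A}). By (\ref{eq:intro:compare}), for both choices of $f$,
\begin{align}\label{eq:pow:f}
\sum_{n=0}^{N-1}\frac1{f(mb^n)}\leq aCN^\varepsilon
\quad\text{and}\quad f(b^n)=O(n+1).
\end{align}

(i) Each exponent with $f(mb^n)\leq W$ contributes at least $1/W$ to the sum
in (\ref{eq:pow:f}).

(ii) For $k\geq1$, put $X_k=\{n\geq2\mid f(b^n)<n^{1-1/k}\}$. These sets
increase with $k$. By (i) with $\varepsilon=\frac1{2k}$, the set $X_k$ has
$O_k(N^{1-1/(2k)})$ elements below $N$. Choose $n_1<n_2<\cdots$ such that
$X_k$ has at most $N/k$ elements below $N$ whenever $N\geq n_k$. Then
$X=\bigcup_k\bigl(X_k\cap[n_k,n_{k+1})\bigr)$ has density zero. Outside $X$,
the lower limit of $\log f(b^n)/\log n$ is at least $1$. The upper limit is
at most $1$ by (\ref{eq:pow:f}).

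(iii) By the Cauchy--Schwarz inequality and (\ref{eq:pow:f}), the sum is at
least $N^{2-\varepsilon}/(aC)$ for every $\varepsilon>0$, and it is $O(N^2)$.
\end{proof}

The uniformity in $m$ extends the result to integers with prime factors in a
fixed finite set. Bounds of Stewart's type for such integers were obtained by
Bugeaud and Kaneko (cf.~\cite{BugKan}).

\begin{corollary}
Let $P$ be a finite set of primes that contains a prime of which $a$ is not a
power, and let $\varepsilon>0$. For $X\geq3$ and $W\geq1$, the number of
positive integers $m\leq X$ that have all their prime factors in $P$ and
satisfy $\nz_a(m)\leq W$ is
$O_{a,P,\varepsilon}\bigl(W(\log X)^{|P|-1+\varepsilon}\bigr)$.
\end{corollary}

\begin{proof}
Take $b$ to be such a prime, and write $m=m'b^n$ with $m'$ coprime to $b$.
There are $O((\log X)^{|P|-1})$ possibilities for $m'$, and $n=O(\log X)$.
Apply Theorem~\ref{thm:A}(i) to each $m'$.
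\end{proof}

\begin{example}\label{ex:pow:sharp}
Let $m=1$. Since $f(b^n)=O(n+1)$, the sum in (\ref{eq:intro:A}) is at least a
constant multiple of $\log N$, and so $\varepsilon=0$ is not allowed. For the
same reason, there is $c>0$ such that $f(b^n)\leq W$ for all $0\leq n<cW$
once $W$ is large. Thus, the factor $W$ in (i) cannot be replaced with a
smaller power of $W$. Finally, independence is necessary: if $a^k=b^l$ for
some $k,l\geq1$, then $f(b^n)$ is bounded.
\end{example}

\section{Sparse rows of the array $\boldsymbol{\{a^ib^jx\}}$}
\label{sect:rows}

This section is devoted to Theorem~\ref{thm:B}. We first draw two
consequences of Proposition~\ref{prop:prel:bases}, in the space $V$ attached
to an arbitrary sequence $N_r\to\infty$. The first one says that a short
linear relation cannot involve digits that are far apart in the array. Its
proof is the standard argument for sums of $S$-units (cf.~\cite{Evertse}).
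Put $e_\infty=0$ and $e_p=-\log|a|_p\geq0$, so that
$\sum_{v\in S}e_v=\log a$.

\begin{lemma}\label{lemma:rows:circuit}
Let $n\geq2$, and let $\xi_1,\ldots,\xi_n$ be a minimal linearly dependent
family in $V$. Suppose that $z_1,\ldots,z_n\in\R^2$ satisfy
$\lambda_v(\xi_k)\leq-\varphi_v(z_k)+e_v$ for all $k$ and all $v\in S$. Then
$h(z_k-z_l)\leq n\log a$ for all $k$ and $l$.
\end{lemma}

\begin{proof}
Any $n-1$ of the vectors form a basis of their span. Let $B_v$ be obtained by
omitting an index $k$ for which $-\varphi_v(z_k)$ is largest. Since
$\sum_v\varphi_v=0$, Proposition~\ref{prop:prel:bases} gives
\begin{align}
0\leq\sum_{v\in S}\sum_{\xi\in B_v}\lambda_v(\xi)\leq
(n-1)\log a-\sum_{v\in S}\max_k\{-\varphi_v(z_k)\}.
\end{align}
By (\ref{eq:prel:height}), the last sum is at least $h(z_k-z_l)$ for all $k$
and $l$.
\end{proof}

The second consequence bounds the total quality of independent approximations
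to one point.

\begin{lemma}\label{lemma:rows:affine}
Let $\eta_1,\ldots,\eta_n\in V$ be affinely independent, and let $c_v(k)$ be
real numbers such that $\lambda_v(\eta_k-\eta_l)\leq\max\{-c_v(k),-c_v(l)\}$
for all $k$, $l$, and $v\in S$. Then
\begin{align}
\sum_{k=1}^n\sum_{v\in S}c_v(k)\leq\sum_{v\in S}\max_kc_v(k).
\end{align}
\end{lemma}

\begin{proof}
Let $k_v$ be an index at which $c_v$ is largest. The vectors
$\eta_k-\eta_{k_v}$ with $k\neq k_v$ form a basis $B_v$ of the span of all
the differences, and $\lambda_v(\eta_k-\eta_{k_v})\leq-c_v(k)$. By
Proposition~\ref{prop:prel:bases}, $\sum_v\sum_{k\neq k_v}c_v(k)\leq0$, which
is the assertion.
\end{proof}

We now look at the array at the resolution $N$. Given $x\in\R$ and positive
integers $K$ and $N$, we divide each row into the {\em cells} $[kN,(k+1)N)$,
and we group the rows into the {\em blocks} $[lN,(l+1)N)$. Put
\begin{align}
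A(j)=\{k\in\Z\mid -K\leq k<2K,\ w_x([kN,(k+1)N),j)\geq1\}.
\end{align}
We say that the $j$-th row is {\em $W$-sparse} if $|A(j)|\leq W$ and $A(j)$
meets $[0,K)$.

\begin{theorem}\label{thm:rows:sparse}
There is a constant $C_0=C_0(a,b)$ with the following property. For every
$K$, there is $N_0$ such that for all $N\geq N_0$, all $x\in\R$, and all
positive integers $W$, at most $C_0W$ of the blocks $[lN,(l+1)N)$ with
$0\leq l<K$ contain a $W$-sparse row.
\end{theorem}

\begin{proof}
With $\kappa$ as in (\ref{eq:prel:kappa}), choose integers
\begin{align}\label{eq:rows:LD}
L>8+\frac{4\log b}{\log a}\quad\text{and}\quad D>1+\frac{L\log a}{\kappa},
\end{align}
and put $C_0=LD$. Assume that the statement fails for some $K$. Then there
are $N_r\to\infty$, $x_r\in\R$, and $W_r$ such that more than $LDW_r$ blocks
contain a $W_r$-sparse row of $x_r$. In particular, $W_r<K/2$. By taking
every $(DW_r)$-th of these blocks, we find $W_r$-sparse rows
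$j_{1,r},\ldots,j_{L,r}$ that lie in blocks whose indices differ pairwise by
at least $DW_r$. After passing to a subsequence, we may assume that $W=W_r$
and the sets $A_t=A(j_{t,r})$ do not depend on $r$. Let $V$ be the space
attached to $\{N_r\}$, and put $y_t=\lim_{r\to\mathcal U}j_{t,r}/N_r$. Then
$0\leq y_t\leq K$, and
\begin{align}\label{eq:rows:apart}
|y_t-y_{t'}|\geq DW-1\geq(D-1)W>\frac{LW\log a}{\kappa}
\quad\text{for }t\neq t'.
\end{align}

For $1\leq t\leq L$ and integers $-K\leq k\leq2K$, let $\eta_{t,k}$ be the
class of the sequence
\begin{align}
u_{x_r}(kN_r,j_{t,r})-u_{x_r}(0,0).
\end{align}
By (\ref{eq:prel:approx}), it belongs to $V$ regardless of the size of $x_r$,
and for every $v\in S$,
\begin{align}\label{eq:rows:main}
\lambda_v(\eta_{t,k}-\eta_{t',k'})\leq
\max\{-\varphi_v(k,y_t),-\varphi_v(k',y_{t'})\}.
\end{align}
By Lemma~\ref{lemma:prel:digits}(c), for $k<k'$,
\begin{align}\label{eq:rows:equal}
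\eta_{t,k}=\eta_{t,k'}\quad\Longleftrightarrow\quad
A_t\cap[k,k')=\emptyset.
\end{align}
We reach a contradiction in three steps.

\medskip

1. {\em Different rows are independent.} For $k\in A_t$, put
$\xi_{t,k}=\eta_{t,k+1}-\eta_{t,k}\neq0$, and let $E_t$ be the span of these
vectors. By (\ref{eq:rows:equal}), $E_t$ contains all differences
$\eta_{t,k}-\eta_{t,k'}$. We claim that the sum $E_1+\cdots+E_L$ is direct.
Choose a basis of each $E_t$ among the $\xi_{t,k}$. If the resulting family
is dependent, then it has a minimal dependent subfamily. This subfamily has
at most $LW$ members, and it involves two different indices $t$ and $t'$. By
(\ref{eq:rows:main}),
\begin{align}
\lambda_v(\xi_{t,k})\leq-\varphi_v(k,y_t)+e_v .
\end{align}
Thus, Lemma~\ref{lemma:rows:circuit} and (\ref{eq:prel:kappa}) yield
$\kappa|y_t-y_{t'}|\leq LW\log a$, contrary to (\ref{eq:rows:apart}).

\medskip

2. {\em The runs of a single row are independent.} A {\em run} of the row $t$
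is a maximal interval of integers $\rho=[\alpha,\beta]\subseteq[-K,2K]$ with
$\alpha<\beta$ on which $k\mapsto\eta_{t,k}$ is constant. We denote the
constant value by $\eta_\rho$, and we put $|\rho|=\beta-\alpha$. Runs of
different rows are regarded as distinct. We claim that for a fixed $t$, the
points $\eta_\rho$ are affinely independent.

List the runs of the row $t$ from left to right as
$\rho_s=[\alpha_s,\beta_s]$, so that $\beta_s<\alpha_{s+1}$, and put
\begin{align}
\zeta_s=\eta_{\rho_{s+1}}-\eta_{\rho_s}
=\eta_{t,\alpha_{s+1}}-\eta_{t,\beta_s}.
\end{align}
By maximality, $\beta_s\in A_t$, and so $\zeta_s\neq0$ by
(\ref{eq:rows:equal}). As functions of the first variable, $\varphi_\infty$
is strictly increasing and each $\varphi_p$ is non-increasing. Hence,
(\ref{eq:rows:main}) gives
\begin{align}
\lambda_\infty(\zeta_s)\leq-\varphi_\infty(\beta_s,y_t)
\quad\text{and}\quad
\lambda_p(\zeta_s)\leq-\varphi_p(\alpha_{s+1},y_t).
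\end{align}
Combining these with (\ref{eq:prel:product}), we obtain, whenever
$\zeta_{s+1}$ is defined,
\begin{align}
\lambda_\infty(\zeta_s)\geq\sum_p\varphi_p(\alpha_{s+1},y_t)
=-\varphi_\infty(\alpha_{s+1},y_t)>-\varphi_\infty(\beta_{s+1},y_t)
\geq\lambda_\infty(\zeta_{s+1}).
\end{align}
The values $\lambda_\infty(\zeta_s)$ are therefore distinct, and the
$\zeta_s$ are linearly independent, as claimed.

\medskip

3. {\em The runs are too long.} By (\ref{eq:rows:equal}), the lengths of the
runs of the row $t$ add up to $3K-|A_t|\geq3K-W$. Since $A_t$ meets $[0,K)$,
no run is longer than $2K$. Let $n_t(s)$ be the number of runs of the row $t$
of length at least $s$. The total length of the runs of this row, with one
longest run omitted, is
\begin{align}\label{eq:rows:total}
\sum_{s\geq1}\max\{n_t(s)-1,0\}\geq K-W\geq\frac K2 .
\end{align}
Go through the runs of all $L$ rows in the order of non-increasing length,
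and keep a run if its value is not in the affine span of the values of the
runs kept so far. Let $\mathcal I$ be the family of the runs that are kept.
Their values are affinely independent. For every $s$, the values of the
members of $\mathcal I$ of length at least $s$ have the same affine span as
the values of all runs of length at least $s$. By Steps 1 and 2, at least
$\sum_t\max\{n_t(s)-1,0\}$ points are needed to span it. Summing over $s$ and
using (\ref{eq:rows:total}), we obtain
\begin{align}\label{eq:rows:greedy}
\sum_{\rho\in\mathcal I}|\rho|\geq\frac{LK}2 .
\end{align}

For a run $\rho=[\alpha,\beta]$ of the row $t$, put
\begin{align}
c_\infty(\rho)=\varphi_\infty(\beta,y_t)\quad\text{and}\quad
c_p(\rho)=\varphi_p(\alpha,y_t).
\end{align}
Then
$\sum_vc_v(\rho)=\varphi_\infty(\beta,y_t)-\varphi_\infty(\alpha,y_t)
=|\rho|\log a$. Apply (\ref{eq:rows:main}) to the right endpoints of two runs
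if $v=\infty$, and to their left endpoints if $v$ is finite. It shows that
$\lambda_v(\eta_\rho-\eta_{\rho'})\leq\max\{-c_v(\rho),-c_v(\rho')\}$.
Consequently, by (\ref{eq:rows:greedy}) and Lemma~\ref{lemma:rows:affine},
\begin{align}
\frac{LK}2\log a\leq\sum_{v\in S}\max_{\rho\in\mathcal I}c_v(\rho)
\leq\sum_{v\in S}\Bigl(2K\bigl|\log|a|_v\bigr|+K\bigl|\log|b|_v\bigr|\Bigr)
=4K\log a+2K\log b.
\end{align}
This contradicts the choice of $L$ in (\ref{eq:rows:LD}).
\end{proof}

Let $F(N)$ denote the supremum over $x\in\R$ of the sum in
(\ref{eq:intro:B}). Clearly, $F(N)\leq N$. The next proposition shows that
enlarging the scale by a factor of $K$ costs only a factor of $O(\log K)$.

\begin{proposition}\label{prop:rows:scale}
There is a constant $C_1=C_1(a,b)$ such that for every integer $K\geq8$ and
every sufficiently large $M$ (depending on $K$),
\begin{align}
F(M)\leq C_1\log_2(12K)\,F(\lceil M/K\rceil).
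\end{align}
\end{proposition}

\begin{proof}
Put $N=\lceil M/K\rceil$, and let $M$ be so large that $N\geq4$ and
$N\geq N_0$, where $N_0$ is provided by Theorem~\ref{thm:rows:sparse}. Then
$\frac34KN\leq M\leq KN$. Fix $x\in\R$, and let $J$ be the set of the rows
$0\leq j<M$ with $w_x([0,M),j)\geq1$. For $j\in J$, the set $A(j)$ meets
$[0,K)$, and so $1\leq|A(j)|\leq3K$. Put
\begin{align}
w(j)=w_x([-2M,3M),j)\quad\text{and}\quad
w_k(j)=w_x([(k-2)N,(k+3)N),j).
\end{align}
For $-K\leq k<2K$, the intervals $[(k-2)N,(k+3)N)$ are contained in
$[-2M,3M)$, because $K\geq8$. No point lies in more than five of them. Thus,
$\sum_{k\in A(j)}w_k(j)\leq5w(j)$, and by the Cauchy--Schwarz inequality,
\begin{align}\label{eq:rows:CS}
\frac1{w(j)}\leq\frac5{|A(j)|^2}\sum_{k\in A(j)}\frac1{w_k(j)}.
\end{align}
Moreover, by Lemma~\ref{lemma:prel:digits}(a) and the definition of $F(N)$,
applied to $a^{kN}b^{lN}x$, for all $k$ and $l$,
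\begin{align}\label{eq:rows:cell}
\sum_{\substack{lN\leq j<(l+1)N\\ k\in A(j)}}\frac1{w_k(j)}\leq F(N).
\end{align}

For $0\leq l<K$ and a power of two $W$ with $1\leq W<6K$, put
\begin{align}
J(W,l)=\{j\in J\mid lN\leq j<(l+1)N,\ W/2<|A(j)|\leq W\}.
\end{align}
These sets partition $J$. Suppose that $J(W,l)$ is non-empty, and let $j_0$
be its smallest element. If $j\in J(W,l)$ and $k\in A(j)$, then by
Lemma~\ref{lemma:prel:digits}(d), the row $j_0$ has a non-zero digit in one
of the cells with indices $k,\ldots,k+\gamma$. Hence, either $A(j_0)$ meets
$[k,k+\gamma]$, or $k\geq2K-\gamma$. It follows that the union of the sets
$A(j)$ over $j\in J(W,l)$ has at most
$(\gamma+1)W+\gamma\leq(2\gamma+1)W$ elements. Therefore, by
(\ref{eq:rows:CS}) and (\ref{eq:rows:cell}),
\begin{align}
\sum_{j\in J(W,l)}\frac1{w(j)}\leq\frac{20}{W^2}\,(2\gamma+1)W\,F(N)
=\frac{20(2\gamma+1)}{W}\,F(N).
\end{align}
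Every row in $J(W,l)$ is $W$-sparse. So, by Theorem~\ref{thm:rows:sparse},
for each $W$, at most $C_0W$ of the sets $J(W,l)$ are non-empty. There are at
most $\log_2(12K)$ values of $W$, and the statement follows with
$C_1=20(2\gamma+1)C_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Since $C_1$ does not depend on $K$, we can choose $K\geq8$ such that
$C_1\log_2(12K)\leq(K/2)^\varepsilon$. Let $C\geq K$ be such that
Proposition~\ref{prop:rows:scale} applies to every $M\geq C$. We show by
induction that $F(M)\leq CM^\varepsilon$. For $M<C$, this follows from
$F(M)\leq M$. For $M\geq C$, one has $\lceil M/K\rceil\leq2M/K<M$, and so
\begin{align}
F(M)\leq\left(\frac K2\right)^{\varepsilon}
C\left(\frac{2M}K\right)^{\varepsilon}=CM^\varepsilon .
\end{align}
This is the assertion of the theorem.
\end{proof}

\begin{example}
The interval $[-2N,3N)$ in Theorem~\ref{thm:B} cannot be replaced with
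$[0,N)$. Let $a=2$, $b=3$, and $x=\frac12$. For $j\geq0$, one has
$d_x(0,j)=-1$, and $d_x(i,j)=0$ for all $i\geq1$. Thus, $w_x([0,N),j)=1$ for
every $j\geq0$, and the modified sum is equal to $N$.
\end{example}

\section{Orbits of the form $\boldsymbol{\{a^ib^jt\}}$ in
$\boldsymbol{\mathbb{T}}$}
\label{sect:orb}

It remains to prove Theorem~\ref{thm:C}. We now read the dictionary in the
opposite direction, from non-zero digits to characters that take values far
from $0$.

\begin{lemma}\label{lemma:orb:count}
For every $\varepsilon>0$, there is $c=c(a,b,\varepsilon)>0$ with the
following property. If $M$ is a positive integer and $t\in\T$ satisfies
$a^{-2\gamma M}<\|t\|\leq a^{-\gamma M}$, then
$\|a^ib^jt\|\geq\frac1{2a}$ for at least $cM^{2-\varepsilon}$ pairs $(i,j)$
with $0\leq i<6\gamma M$ and $0\leq j<M$.
\end{lemma}

\begin{proof}
Put $x=\|t\|$ and $N=2\gamma M$. Then $\|a^ib^jt\|=\|a^ib^jx\|$ for all
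$i,j\geq0$. For $0\leq j<M$, one has $b^jx<\frac12$ and $a^Nb^jx>1$. By
Lemma~\ref{lemma:prel:digits}(e), the first non-zero digit of the $j$-th row
of $x$ lies in $[0,N)$. In particular, $w_x([-2N,3N),j)=w_x([0,3N),j)$. By
Theorem~\ref{thm:B} and the Cauchy--Schwarz inequality,
\begin{align}
\sum_{j=0}^{M-1}w_x([0,3N),j)\geq\frac{M^2}{C(2\gamma M)^\varepsilon}.
\end{align}
The statement follows by Lemma~\ref{lemma:prel:digits}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\sigma$ denote the supremum in the statement. The set $\T\backslash\{0\}$
is the union of $Y_0=\{t\mid\|t\|>a^{-\gamma}\}$ and the sets
\begin{align}
Y_M=\{t\mid a^{-2\gamma M}<\|t\|\leq a^{-\gamma M}\},\qquad M=1,2,4,8,\ldots
\end{align}
If $t\in Y_0$, then by Lemma~\ref{lemma:prel:digits}(b) and (c),
$\|a^it\|\geq\frac1{2a}$ for some $0\leq i<\gamma$. Thus,
$\mu(Y_0)\leq\gamma\sigma$. For $M\geq1$, integrating the count in
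Lemma~\ref{lemma:orb:count} over $Y_M$ gives
\begin{align}
cM^{2-\varepsilon}\mu(Y_M)\leq6\gamma M^2\sigma,\quad\text{that is,}\quad
\mu(Y_M)\leq\frac{6\gamma}{c}M^\varepsilon\sigma .
\end{align}
If $Y_M$ contains a point with $\|t\|\geq1/Q$, then $a^{\gamma M}\leq Q$, and
so $M\leq\log Q$. The sum of $M^\varepsilon$ over the powers of two
$M\leq\log Q$ is $O_\varepsilon((\log Q)^\varepsilon)$, which completes the
proof.
\end{proof}

\begin{corollary}
For every $\varepsilon>0$, there is $c=c(a,b,\varepsilon)>0$ with the
following property. Let $q\geq3$ be coprime to $ab$, let $G$ be the subgroup
of $(\Z/q\Z)^\times$ generated by $a$ and $b$, and let $m$ be an integer not
divisible by $q$. Then at least $c|G|(\log q)^{-\varepsilon}$ of the elements
$g\in G$ satisfy $\|mg/q\|\geq\frac1{2a}$.
\end{corollary}

\begin{proof}
Let $\mu$ be the image of the uniform probability measure on $G$ under
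$g\mapsto mg/q$. It is invariant under multiplication by $a$ and by $b$, and
it is concentrated on $\{t\mid\|t\|\geq1/q\}$. Apply Theorem~\ref{thm:C} with
$Q=q$.
\end{proof}

\begin{example}\label{ex:orb:one}
Let $n\geq2$, and let $\mu$ be the uniform probability measure on
$\{a^{-1},\ldots,a^{-n}\}$. For a prime base, this is an initial segment of
the null sequence studied in \cite[\S5]{DikLuk}. With $Q=a^n$, one has
$\mu\{t\mid\|t\|\geq1/Q\}=1$, while
$\mu\{t\mid\|a^it\|\geq\frac1{2a}\}\leq2/n$ for every $i\geq0$. Hence,
Theorem~\ref{thm:C} fails for every $\varepsilon<1$ if the supremum is taken
over the powers of $a$ alone.
\end{example}

\end{document}
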